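\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{constraint}{Constraint}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfc}{\mathsf c}
\newcommand{\se}{\mathsf e}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
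\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ch}{ch}

\title[Lagrangian tori for the NLS]{Lagrangian tori for the cubic Schr\"odinger equation in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the cubic non--linear Schr\"odinger equation on $\T^d$, $d\geq2$, with no external parameters, has invariant tori of full dimension. They are Lagrangian, carry almost periodic solutions which are analytic in space, and accumulate on every elliptic plane wave. The resonances are removed by exciting distant Fourier modes, selected by arithmetic constraints.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In this paper we construct invariant tori of full dimension for the cubic non--linear Schr\"odinger equation (NLS) on $\T^d=\R^d/2\pi\Z^d$, $d\geq 2$:
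\begin{equation}\label{nls}
\ii u_t+\Delta u=\kappa|u|^2u,\qquad \kappa=\pm1 .
\end{equation}
The equation contains no potential and no other parameter. All integrals over tori are normalized, and we write $u=\sum_{k\in\Z^d}u_ke^{\ii k\cdot x}$. Then \eqref{nls} is the Hamiltonian system $\ii\dot u_k=\partial H/\partial\bar u_k$ with
\[
H=\sum_k|k|^2|u_k|^2+\frac\kappa2\sum_{k_1+k_3=k_2+k_4}u_{k_1}\bar u_{k_2}u_{k_3}\bar u_{k_4}.
\]
It conserves the {\em mass} $\LL=\sum|u_k|^2$ and the {\em momentum} $\sum k|u_k|^2$.

\subsection{Preliminaries}
The linear equation preserves the tori $\{|u_k|^2=\xi_k\}$, and for a typical initial datum all the $\xi_k$ are positive. The analogue for \eqref{nls} of Kolmogorov's theorem should therefore concern tori on which {\em every} mode is excited.

For $d\geq2$ the first obstacle appears in degree four. The linear frequencies are integers, and each rectangle with vertices in $\Z^d$ gives a resonant monomial which is not a function of the actions. M.~Procesi and C.~Procesi \cite{PP1} showed that the resulting normal form can be reduced to constant coefficients when the set $S$ of excited modes, the {\em tangential sites}, is {\em generic}. This led to KAM tori of any finite dimension \cite{PP2,PP3}. A generic set contains no right triangle, so this theory cannot reach $S=\Z^d$. The rectangles have a real dynamical effect, since they drive the growth of Sobolev norms \cite{CKSTT,Ch}.

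The second obstacle is the lack of parameters. The frequencies have to be moved by means of the actions, so one needs a non--degeneracy property of the action--to--frequency map which survives the addition of infinitely many sites. On the circle one compares this map with a diagonal one \cite{BGR,BP}. For $d\geq2$ the rectangles produce infinitely many off--diagonal entries as large as the diagonal ones, however small the solution is (see Lemma \ref{basegood}).

\subsection{The object of this paper}
Our main result, Theorem \ref{teo1}, is that \eqref{nls} has non--resonant Lagrangian invariant tori with $S=\Z^d$. We find them arbitrarily close to any plane wave whose mass $\xi$ satisfies $1+2\kappa\xi>0$, which is the condition for the plane wave to be elliptic. In the defocusing case the mass is arbitrary.

We start from the plane wave and add one site at a time, with rapidly decreasing amplitudes. Before a prescribed site $j$ can be added, one must know that no resonance involving its frequency holds identically in the actions already present. We do not prove this a priori. We {\em destroy} these resonances, by first exciting finitely many auxiliary sites which lie very far away. Three facts make this possible.

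\smallskip
{\it Distant sites can always be added.} Congruence conditions on a distant site $v$ eliminate most of the resonances in which it could take part. Those which remain and are not harmless involve an odd number of tangential frequencies. On the other hand, the action of $v$ moves its own frequency with speed close to $-\kappa$, and the frequencies of much more distant modes with speed close to a multiple of $4$. Hence the absence of odd resonances propagates from one step to the next.

\smallskip
{\it Two distant sites act as an external parameter.} If $v'$ is much larger than $v$ and almost orthogonal to $v-p$, then the mixed derivative of the frequencies in the actions of $v$ and $v'$ detects their response to a Fourier multiplier supported at $p$. This breaks any given resonance.

\smallskip
{\it Finitely many distant sites suffice.} The resonances involving $j$ form a countable compact set, stratified by dimension, and can be removed by descending induction.

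\subsection{Some related literature}
Finite dimensional tori for the NLS without parameters were found by Kuksin and P\"oschel \cite{KP} for $d=1$. For $d\geq 2$ they were found by Bourgain \cite{Bo98}, Geng, Xu and You \cite{GXY}, Wang \cite{W}, and Procesi and Procesi \cite{PP2,PP3}, under restrictions on the tangential sites. With infinitely many external parameters, tori of full dimension were obtained on the circle by P\"oschel \cite{Po}, for a smoothing non--linearity, and by Bourgain \cite{Bo05}; see also \cite{BMP}. Cong, Wu and Wu \cite{CWW} treat $\T^d$ with a convolution potential.

The closest results are those of Bernier, Gr\'ebert and Robert \cite{BGR} and of Bernier and Procesi \cite{BP}, both for small solutions on the circle without parameters. The first paper constructs infinite dimensional tori on sparse sets of sites. The second allows any set of sites and obtains Lagrangian tori. Both admit more general non--linearities than ours. We know of no earlier construction of tori of full dimension for the NLS without parameters in dimension $d\geq2$.

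Several of our tools are borrowed. The addition of one site at a time goes back to \cite{Po} and, with internal parameters, to Berti and Biasco \cite{BB} and to \cite{BGR}. Our Lipschitz condition at infinity, with the pigeonhole argument of Appendix \ref{appmeas}, is a variant of the T\"oplitz--Lipschitz property of Eliasson and Kuksin \cite{EK} and of the quasi--T\"oplitz property of \cite{PX,PP2}. The non--degeneracy condition is of R\"ussmann's type \cite{Ru}. The diagonalization at the plane wave is Bogoliubov's, as used in \cite{FGL}. Arithmetic conditions on the sites appear in \cite{GXY,PP1}. Chen \cite{Ch} computes the second order shift of high frequencies along one dimensional solutions and tunes it by auxiliary modes, with the opposite aim of creating resonances.

\subsection{Description of the paper}
Section \ref{form} introduces a compactification of $\Z^d$ and our class of Hamiltonians. The results are stated in Section \ref{results}. In Section \ref{nf} we define the normal forms on which the induction is performed and impose Constraints \ref{co1} and \ref{co2}. In Section \ref{arith} we select the distant sites and impose Constraints \ref{co3} and \ref{co4}. Section \ref{add} shows that the four constraints are preserved when a suitable site is added. In Section \ref{asy} we compute the effect of a distant site on the frequencies. This is used in Section \ref{rel}, the heart of the argument, to remove the resonances of a prescribed site. Section \ref{end} concludes the proofs. The two appendices contain the KAM iteration and the measure estimate.

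\section{Hamiltonian formalism}\label{form}
We fix $\alpha>0$ and denote by $\mathcal A_\alpha$ the Banach algebra with norm $\|u\|_\alpha=\sum e^{\alpha|k|}|u_k|$. We put $\jap k=1+|k|$, and $\delta_k$ is the standard basis of $\ell^1=\ell^1(\Z^d;\CC)$.

Multiplying $u$ by $e^{2\ii\kappa\LL t}$ replaces $H$ by $H-\kappa\LL^2$. We embed this Hamiltonian in the family
\begin{equation}\label{Hl}
H_\lambda=H-\kappa\LL^2+\sum_kV_k|u_k|^2+\sum_{b\neq0}W_b|\rho_b|^2,\qquad \rho=|u|^2=\sum_b\rho_be^{\ii b\cdot x},
\end{equation}
where $\lambda=(V,W)$ lies in a small ball of the real space $\ell^\infty\times\ell^\infty$. {\em All our solutions are constructed at $\lambda=0$.} The parameter $\lambda$ only serves to name certain derivatives.

\subsection{The sites at infinity}
Let $\ch(s,t)=|s-t|(1+s^2)^{-1/2}(1+t^2)^{-1/2}$ be the chordal distance on $\R\cup\{\infty\}$. For $h,h'\in\Z^d$ set
\[
\dist(h,h')=\sup_{b\in\Z^d\setminus0}\frac1{|b|}\ch\Big(\frac{h\cdot b}{|b|},\frac{h'\cdot b}{|b|}\Big).
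\]
The inequality $\sqrt{1+s^2}\leq\jap{s-t}\sqrt{1+t^2}$ gives
\begin{equation}\label{dist}
\dist(h+p,h'+p)\leq\jap p^2\dist(h,h'),\qquad \dist(h,h')\geq\tfrac12\jap h^{-2}\quad\text{if }h\neq h'.
\end{equation}

Let $X$ be the completion of $\Z^d$. A point $\fh\in X$ is determined by the limits $\fh\cdot b\in\Z\cup\{\infty\}$, and the topology is that of pointwise convergence of these limits. So $X$ is compact. The vectors $b$ with $\fh\cdot b$ finite form a primitive subgroup $\Lambda_\fh\subset\Z^d$, on which $b\mapsto\fh\cdot b$ is linear. We identify $\fh$ with the affine space
\[
\{p\in\R^d:\ p\cdot b=\fh\cdot b\ \text{ for all }b\in\Lambda_\fh\}.
\]
In particular $X$ is countable, and $\{\fh:p\in\fh\}$ is closed for each $p\in\Z^d$. Fixing the values of $\fh\cdot b$ on a basis of $\Lambda_\fh$ defines an open set. Hence
\begin{equation}\label{strata}
\text{in a neighborhood of $\fh$ all other points of $X$ have smaller dimension.}
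\end{equation}
The points of $\Z^d$ are isolated, so the set $X_+=X\setminus\Z^d$ of {\em sites at infinity} is compact. We call $\fg=\R^d\in X_+$ the {\em generic point}.

\subsection{Hamiltonians near a torus}
Let $S=\{v_1,\dots,v_n\}\subset\Z^d$ and $S^c=\Z^d\setminus S$. For $\ell\in\Z^n$ put $|\ell|=\sum|\ell_i|$, $\pi\ell=\sum\ell_iv_i$ and $\eta(\ell)=\sum\ell_i$. The dynamical variables are $\theta\in\T^n$, $y\in\R^n$ and $z\in\ell^1(S^c)$, with $z^+=z$, $z^-=\bar z$. The equations of motion of $G$ are $\dot F=\{F,G\}$, where
\[
\{F,G\}=\partial_yF\cdot\partial_\theta G-\partial_\theta F\cdot\partial_yG-\ii\sum_k(\partial_{z_k}F\,\partial_{\bar z_k}G-\partial_{\bar z_k}F\,\partial_{z_k}G).
\]
The parameters are $(\xi,\lambda)$, with $\xi$ in a closed cube $B\subset(0,\infty)^n$. For functions of the parameters we use the algebra norm $\|f\|_{C^3}=\sum_{i\leq3}\sup\|D^if\|/i!$. We consider series
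\[
F=\sum_{\ell\in\Z^n}\sum_{\beta\in\mathbb N^n}\sum_{q\geq0}\sum_{\sigma\in\{\pm\}^q}e^{\ii\ell\cdot\theta}y^\beta\sum_{k_1,\dots,k_q}F_{\ell\beta\sigma}(k_1,\dots,k_q)\,z_{k_1}^{\sigma_1}\cdots z_{k_q}^{\sigma_q},
\]
whose coefficients are symmetric in the pairs $(k_i,\sigma_i)$ and vanish if some $k_i\in S$. The {\em degree} of a monomial is $2|\beta|+q$. We say that $F$ is {\em invariant} if its monomials conserve momentum and mass:
\begin{equation}\label{cons}
\pi\ell+\sum\sigma_ik_i=0,\qquad\eta(\ell)+\sum\sigma_i=0.
\end{equation}

Let $F$ be invariant and $q\geq2$. Single out two of the indices, say $k_1,k_2$, fix the others, and let $k_2$ be determined by \eqref{cons}. The coefficient becomes a function of $k_1$. We denote by $\Lip F_{\ell\beta\sigma}$ the least $C$ such that, for $\lambda=0$, all $\xi$ and all these choices, this function is Lipschitz for $\dist$ with constant $C\prod_{i\geq3}\jap{k_i}^2$. For $q\leq1$ we put $\Lip F_{\ell\beta\sigma}=0$. For $0<s,r\leq1$ our norms are
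\begin{align*}
|F|_{s,r}&=\sum e^{s|\ell|+\alpha|\pi\ell|}r^{2|\beta|+q}\jap{\pi\ell}^2\sup_k\|F_{\ell\beta\sigma}(k)\|_{C^3},\\
\|F\|_{s,r}&=|F|_{s,r}+\sum e^{s|\ell|+\alpha|\pi\ell|}r^{2|\beta|+q}\Lip F_{\ell\beta\sigma}.
\end{align*}
The first one is defined also when $F$ is not invariant. If it is finite, $F$ is analytic for $|{\rm Im}\,\theta_i|<s$, $|y_i|<r^2$, $\|z^\pm\|_{\ell^1}<r$.

\begin{lemma}\label{alg}
Let $F,G$ be invariant, let $\mathcal L=\{\cdot,G\}$, and let $\mathfrak o$ multiply each monomial by $|\ell|$ plus its degree. Then, for $0<\delta\leq s/4$,
\begin{gather*}
\|FG\|_{s,r}\leq C\|F\|_{s,r}\|G\|_{s,r},\qquad\|\{F,G\}\|_{s,r}\leq Cr^{-2}\|\mathfrak oF\|_{s,r}\|\mathfrak oG\|_{s,r},\\
\|\mathcal L^iF\|_{s-2\delta,re^{-2\delta}}\leq i!\,\big(Cr^{-2}\delta^{-2}\|G\|_{s,r}\big)^i\|F\|_{s,r}.
\end{gather*}
The same bounds hold for $|\cdot|$, even if $F$ is not invariant.
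\end{lemma}
\begin{proof}
Take two tensors $F'=F_{\ell\beta\sigma}$ and $G'=G_{\ell'\beta'\sigma'}$, on which $\mathfrak o$ acts by $o$ and $o'$. Their bracket is a sum of at most $2oo'$ products of $F'$ and $G'$, with either no contracted index or one, say $k_0$. Since $G$ is invariant, $k_0$ is determined by the other indices of $G'$, so no summation occurs. The weights are submultiplicative and symmetrization does not increase the norms. This gives the first two bounds for $|\cdot|$.

For the Lipschitz constants, let $P_F$ and $P_G$ be the products of the $\jap{k_i}$ over the fixed, uncontracted indices of the two factors. Up to exchanging $F$ and $G$ there are three cases.

If $k_1,k_2$ both belong to $F'$, then $k_0$, if present, is fixed and $\jap{k_0}\leq\jap{\pi\ell'}P_G$. The contribution to $\Lip$ is at most $\jap{\pi\ell'}^2\Lip F'\sup|G'|$.

If $k_1$ belongs to $F'$, $k_2$ to $G'$, and there is a contraction, then $k_0=\pm k_1+p$ with $\jap p\leq\jap{\pi\ell}P_F$. By \eqref{dist} the contribution is at most $\Lip F'\sup|G'|+\jap{\pi\ell}^2\sup|F'|\Lip G'$.

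If $k_1$ belongs to $F'$, $k_2$ to $G'$, and there is no contraction, the product is supported at a single $k_1$, with $\jap{k_1}\leq\jap{\pi\ell}P_F$. By \eqref{dist} the contribution is at most $2\jap{\pi\ell}^2\sup|F'|\sup|G'|$.

Finally $\|\mathfrak oF\|_{s-\delta,re^{-\delta}}\leq\delta^{-1}\|F\|_{s,r}$. Spending $\delta$ on $G$, and $\delta/i$ on each of the $i$ brackets, gives the last bound.
\end{proof}
Thus the flow of a small real invariant $G$ is an analytic symplectic map, which acts on series by $e^{\mathcal L}$. By conservation of momentum it preserves the subspace $\sum\jap k^2|z_k|<\infty$. Identities involving the unbounded part of the Hamiltonian are meant on this subspace, or as identities between Taylor coefficients.

\subsection{The homological equation}
A {\em system of frequencies} is a family of real functions $\mu_k(\xi,\lambda)$, $k\in\Z^d$, which is bounded in $C^3$ and, for $\lambda=0$, Lipschitz in $k$ for $\dist$ uniformly in $\xi$. We set
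\begin{equation}\label{N}
\Omega_k=|k|^2+\mu_k,\quad\omega_i=\Omega_{v_i},\quad\nu_i=\mu_{v_i},\qquad N=\omega\cdot y+\sum_{k\in S^c}\Omega_k|z_k|^2 .
\end{equation}
For $\lambda=0$ the functions $\mu_\fh$ are defined for all $\fh\in X$ by continuity, and by the $C^3$ bound they depend continuously on $\fh$ in $C^2(B)$. For $\lambda\neq0$ we fix, for each $\fh\in X_+$, an ultrafilter on $\Z^d$ converging to $\fh$, and take all limits $h\to\fh$ along it. This defines $\mu_\fh$, and its derivatives of order $\leq2$ are the limits of those of $\mu_h$. We extend any other bounded family in the same way.

A monomial $\fm$ satisfies $\{N,\fm\}=\ii D\fm$, where $D=\omega\cdot\ell+\sum\sigma_i\Omega_{k_i}$ is its {\em divisor}.
\begin{definition}
A monomial is {\em principal} if it is $e^{\ii\ell\cdot\theta}$ times one of $1$, $z^\pm_k$, $z_h^\pm z_k^\pm$, $y_i$, $y_iz_k^\pm$. For $w\in S^c$, it is {\em $w$--principal} if it is principal after deleting the factors $z_w^\pm$. In this case $m$ denotes its degree in $z_w$ minus its degree in $\bar z_w$.
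\end{definition}
By \eqref{cons}, an invariant principal monomial with $\ell=0$ is $1$, $y_i$ or $|z_k|^2$. An invariant $w$--principal monomial with $(\ell,m)=0$ is one of these times a power of $|z_w|^2$. We call these monomials {\em trivial}.

Fix an even smooth $\varphi$, equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\infty)$. Given $0<\gamma\leq1$ and $\tau>0$, put $\gamma_\ell=\gamma\jap\ell^{-\tau}$ and $\varphi_\ell(t)=t^{-1}\varphi(t/\gamma_\ell)$. Let $\cS$ multiply each monomial by $\ii\varphi_\ell(D)$. Then $\{N,\cS\fm\}=-\fm$ wherever $|D|\geq\gamma_\ell/2$.

\begin{lemma}\label{homol}
Let $F$ be invariant and consist of principal monomials, or of $w$--principal monomials of degree $\leq M$. Then $\|\cS F\|_{s-\delta,r}\leq C(\gamma\delta)^{-c}\|F\|_{s,r}$. Here $c$ depends only on $\tau$, and $C$ on $\tau,S,M,w$ and the bounds on the frequencies. The same holds for $|\cdot|$, with $C$ independent of $w$.
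\end{lemma}
\begin{proof}
We have $\|\varphi_\ell(D)\|_{C^3}\leq C\gamma_\ell^{-4}\jap\ell^3$, which settles $|\cdot|$. Consider the Lipschitz constants. If one of $k_1,k_2$ has to equal $w$, at most two values of $k_1$ occur. They satisfy $\jap{k_1}\leq\jap w\jap{\pi\ell}\prod_{i\geq3}\jap{k_i}$, so \eqref{dist} applies. The same remark shows that selecting monomials according to their degree in $z_w^\pm$ is a bounded operation in each total degree.

Otherwise all the fixed indices equal $w$. If $\sigma_1=-\sigma_2$, then $\pm D=a-2k_1\cdot b+\mu_{k_1}-\mu_{k_1+b}$, with $|b|\leq C\jap\ell$ and $|a|\leq C\jap\ell^2$ independent of $k_1$. So $D$ is Lipschitz from $\dist$ to $\ch$ with constant $C\jap\ell^6$, while $\varphi_\ell$ is Lipschitz for $\ch$ with constant $C\gamma_\ell^{-2}$. If $\sigma_1=\sigma_2$, then $|\varphi_\ell(D)|\leq C\gamma_\ell^{-1}\jap\ell\jap{k_1}^{-2}$ and we use \eqref{dist} again. The powers of $\jap\ell$ are absorbed by $e^{-\delta|\ell|}$.
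\end{proof}

\section{Main dynamical results}\label{results}
We give $\T^{\Z^d}$ the product topology. A real subspace of $L^2(\T^d;\CC)$ is {\em Lagrangian} if it equals its orthogonal for the symplectic form ${\rm Im}\int u\bar v$.

\begin{theorem}\label{teo1}
Let $d\geq2$, $\kappa=\pm1$ and $\alpha,\delta>0$. Let $\xi^0>0$ satisfy $1+2\kappa\xi^0>0$. There exist actions $\xi_k>0$ and frequencies $\hat\omega_k\in\R$, $k\in\Z^d$, and a continuous injective map $\Psi:\T^{\Z^d}\to\mathcal A_\alpha$ with the following properties.

\smallskip\noindent
i) {\bf Invariance:} For every $\theta$, the function $u(t)=\Psi(\theta-\hat\omega t)$ solves \eqref{nls}.

\smallskip\noindent
ii) {\bf Non--resonance:} The number $1$ and the $\hat\omega_k$ are linearly independent over $\mathbb Q$.

\smallskip\noindent
iii) {\bf Full dimension:} The derivatives $\partial_{\theta_k}\Psi$ exist and are continuous. For every $\theta$, the map $\delta_k\mapsto\xi_k^{-1/2}\partial_{\theta_k}\Psi(\theta)$ extends to an automorphism of the complex Banach space $\ell^1$, and the closed real span of the $\partial_{\theta_k}\Psi(\theta)$ in $L^2$ is Lagrangian.

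\smallskip\noindent
iv) {\bf Closeness to the plane wave:} $\|\Psi(\theta)-\sqrt{\xi^0}\,e^{\ii\theta_0}\|_\alpha<\delta$ for every $\theta$.
\end{theorem}
\begin{proof}See \S\ref{end}.\end{proof}

The intermediate steps give tori whose tangential sites contain any prescribed configuration, however resonant.
\begin{theorem}\label{teo2}
Every finite subset of $\Z^d$ is contained in a finite set $S$ with the following property. Equation \eqref{nls} has a family of analytic invariant tori with tangential sites $S$, whose actions fill a set of positive measure in $\R^S$. The linearized equation in the normal directions is reducible to $\ii\dot z_k=\Omega_kz_k$, $k\in S^c$, with all the $\Omega_k$ real.
\end{theorem}
\begin{proof}See \S\ref{end}.\end{proof}

\begin{corollary}
Equation \eqref{nls} has almost periodic solutions, analytic in $x$, which are dense in a Lagrangian torus. They can be taken arbitrarily small in $\mathcal A_\alpha$ or, if $\kappa=1$, of arbitrarily large mass.
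\end{corollary}
\begin{proof}
Apply Kronecker's theorem to i) and ii), and choose $\xi^0,\delta$ in iv).
\end{proof}

\begin{remark}
A Galilean transformation gives the same result near the plane waves $\sqrt{\xi^0}e^{\ii p\cdot x}$. The actions $\xi_k$ decay extremely fast, at a rate which we do not estimate. As in \cite{BP}, we do not claim that $|u_k|^2$ stays comparable to $\xi_k$, nor that the tori are typical. We use as tangent space the closed span of the derivatives of the conjugacy, whereas \cite{BP} works with tangent cones.
\end{remark}

\section{A normal form}\label{nf}
For a function $F$ of the parameters we write $JF=(\nabla_\xi F,\nabla^2_\xi F)|_{\lambda=0}$. Notice that $JF$ does not include the value of $F$. From now on $\tau=\tau(n,d)$ is the exponent of Lemma \ref{meas}.

\begin{definition}\label{defnf}
A {\em normal form} on $S=\{v_1=0,v_2,\dots,v_n\}$ consists of the following data, defined for all the parameters and for some $s,r>0$.
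\begin{enumerate}
\item[(a)] An injective real symplectic map $u=\Phi(\theta,y,z)$. It commutes with translations and phase rotations, the basic cycles of the torus $y=z=0$ have actions $\xi_1,\dots,\xi_n$, and $\LL\circ\Phi=\sum(\xi_i+y_i)+\sum|z_k|^2$. The series $U=\sum_ku_k\circ\Phi$, of which $u_k\circ\Phi$ is the part of momentum $k$, has $|U|_{s,r}<\infty$.
\item[(b)] A system of frequencies such that $J\nu_1,\dots,J\nu_n$ are linearly independent at each point of $B$.
\item[(c)] A real invariant series $R$ with no principal monomials and $\|R\|_{s,r}<\infty$.
\item[(d)] A set $\cK\subset B$ of positive measure. For $\xi\in\cK$ the identity
\begin{equation}\label{conj}
H_\lambda\circ\Phi={\rm const}(\xi,\lambda)+N+R
\end{equation}
holds at $(\xi,0)$, together with its derivatives of order $\leq2$ in the parameters. Moreover, for some $\gamma=\gamma(\xi)>0$, the {\em Melnikov conditions} hold: $|D|\geq\gamma\jap\ell^{-\tau}$ for all non--trivial invariant principal monomials.
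\end{enumerate}
\end{definition}

\begin{definition}
A point $\xi\in\cK$ is {\em typical} if, at $\lambda=0$:
\begin{enumerate}
\item[(T1)] For every $M$ there are $\gamma,L>0$ such that
\[
\dist\Big(\nu\cdot\ell+\sum_{i=1}^4m_i\mu_{\fh_i},\Z\Big)\geq\gamma|\ell|^{-\tau}\quad\text{for }|\ell|\geq L,\ m_i\in\Z,\ |m_i|\leq M,\ \fh_i\in X,
\]
and $\xi$ is a density point of the subset of $\cK$ where these inequalities hold.
\item[(T2)] If $F$ is a finite integer combination of the $\mu_\fh$ and of $\sum\xi_i$, and $JF(\xi)\neq0$, then $F(\xi)\notin\Z$.
\end{enumerate}
\end{definition}
Almost every point of $\cK$ is typical. For (T1) use (b), Lemma \ref{meas} and the Lebesgue density theorem. For (T2), there are countably many $F$, and $JF=0$ almost everywhere on each level set of a $C^2$ function. A {\em marked} normal form is one with a chosen typical point $\xi^*$. Unless we say otherwise, functions of the parameters are evaluated at $(\xi^*,0)$.

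\subsection{The plane wave}\label{plane}
Let $S=\{0\}$, let $B$ be a small interval around $\xi^0$, and put $u_0=\sqrt{\xi+y}\,e^{\ii\theta}$. We have
\[
H_\lambda=V_0\LL-\frac\kappa2\LL^2+\sum_{k\neq0}(|k|^2+V_k-V_0)|u_k|^2+\sum_{b\neq0}\Big(\frac\kappa2+W_b\Big)|\rho_b|^2,
\]
and $\rho_b=\bar u_0u_b+u_0\bar u_{-b}$ up to terms quadratic in the other modes. Set
\[
\kappa_k=\kappa+W_k+W_{-k},\quad a_k=|k|^2+\tfrac12(V_k+V_{-k})-V_0,\quad\tanh2t_k=\frac{\kappa_k\xi}{a_k+\kappa_k\xi}.
\]
The $t_k$ are real because $1+2\kappa\xi>0$, and $t_k=O(|k|^{-2})$. Substitute
\[
u_k=\cosh t_k\,z_k-\sinh t_k\,e^{2\ii\theta}\bar z_{-k},
\]
and replace $y$ by $y+\sum_{k\neq0}(|z_k|^2-|u_k|^2)$. This map is the flow of an invariant quadratic Hamiltonian. It gives \eqref{conj} with $\mu_0=V_0-\kappa\xi$ and
\begin{equation}\label{bog}
\Omega_k=\mu_0+\tfrac12(V_k-V_{-k})+\sqrt{a_k^2+2\kappa_k\xi a_k}.
\end{equation}
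At $\lambda=0$ we have $\mu_k=O(|k|^{-2})$. By \eqref{dist}, $\mu_k$ and $t_k$ are Lipschitz in $k$, and the norms of $R$ and $U$ are finite for small $r$, as in Lemma \ref{alg}. Conservation of momentum excludes the monomials $yz^\pm_k$. The only non--trivial invariant principal monomials are $e^{-2\ii\theta}z_kz_{-k}$ and their conjugates, for which $|D|=2|k|\sqrt{|k|^2+2\kappa\xi}$. So we have a normal form with $\cK=B$. We mark it at a typical point close to $\xi^0$.

\subsection{Comparison with the plane wave}
To a marked normal form we attach three objects. The first is the embedding $\Psi(\theta)=\Phi(\theta,0,0)$, with values in $\mathcal A_\alpha$. The second is the operator $T$ on $\ell^\infty$ given by $(TV)_k=\partial_V\mu_k[V]$. The third is, for $\vartheta\in\T^{\Z^d}$, the operator $E(\vartheta)$ on $\ell^1$ with columns
\[
E\delta_{v_i}=\frac{\partial_{\theta_i}\Phi}{\ii\sqrt{\xi_i}e^{\ii\theta_i}},\qquad E\delta_k=\partial_{z_k}\Phi-e^{-2\ii\vartheta_k}\partial_{\bar z_k}\Phi\quad(k\in S^c),
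\]
evaluated at $\theta_i=\vartheta_{v_i}$, $y=z=0$. Let $T^1,E^1$ be these operators for the plane wave. By \eqref{bog}, $(T^1V)_0=V_0$ and
\[
(T^1V)_k=V_0+\tfrac12(V_k-V_{-k})+\cosh2t_k\,\big(\tfrac12(V_k+V_{-k})-V_0\big).
\]
The inverse is obtained by replacing $\cosh2t_k$ with its reciprocal. It has norm at most $2$ and preserves the space $c_0$ of sequences tending to zero. Also $E^1\delta_0=\delta_0$ and $E^1\delta_k=\cosh t_k\,\delta_k+e^{2\ii(\vartheta_0-\vartheta_k)}\sinh t_k\,\delta_{-k}$. So $E^1$ is invertible, with $\|(E^1)^{-1}\|\leq C_1:=\sup e^{|t_k|}$.

\begin{constraint}\label{co1}$\|T-T^1\|<1/10$.\end{constraint}
\begin{constraint}\label{co2}$\sup_\vartheta\|E(\vartheta)-E^1(\vartheta)\|<1/(2C_1)$.\end{constraint}

Since $R$ has no principal monomials, the torus $y=z=0$ is invariant, with $\dot\theta=-\omega$. The complexified linearized equations have the solution $z_k=e^{-\ii\Omega_kt}$, all other components being zero. The corresponding variation of $(u,\bar u)$ is $e^{\ii(k\cdot x-\Omega_kt)}(f,g)$, where $f=\sum f_\ell e^{\ii(\ell\cdot\theta+\pi\ell\cdot x)}$ and likewise for $g$. By (a), $|f_\ell|+|g_\ell|\leq Ce^{-s|\ell|}$ uniformly in $k$, and $\int(|f|^2-|g|^2)dx=1$. The mass has no linear variation. So, with $\partial=-\ii\omega\cdot\partial_\theta$ and $\mu=\mu_k$,
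\begin{equation}\label{flo}
\begin{aligned}
(\partial+\mu+2\ii k\cdot\nabla+\Delta)f&=\cV f+\cW g,\\
(-\partial-\mu-2|k|^2+2\ii k\cdot\nabla+\Delta)g&=\cV g+\cW^*f.
\end{aligned}
\end{equation}
Here $\cV=2\kappa(u\bar u-\LL)$, $\cW=\kappa u^2$, $\cW^*=\kappa\bar u^2$, and $\int\cV dx=0$. We denote by $\av\cdot$ the average over $x$ and all the angles. The number $\av f$ is the average of the $k$--th diagonal entry of $E$. So Constraint \ref{co2} gives $|\av f|\geq\frac12$.

\begin{lemma}\label{mug}
Under Constraint \ref{co2} we have $\mu_\fg=0$ and $J\mu_\fg=0$.
\end{lemma}
\begin{proof}
Let $k\to\fg$ in \eqref{flo}. The right hand sides are bounded. On the left, $f_\ell$ is multiplied by $-2k\cdot\pi\ell+O_\ell(1)$ and $g_\ell$ by $-2|k|^2+O_\ell(|k|)$. Thus $g\to0$ and $f-\int fdx\to0$. Averaging the first equation gives $\mu_k\av f\to0$. The same argument applies to the Taylor polynomials of order two in $\xi-\xi^*$.
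\end{proof}

\subsection{Birkhoff normal form at one normal site}\label{birk}
\begin{definition}
A site $w\in S^c$ is {\em non--resonant of order $M$}, with constant $\gamma$, if $|D|\geq\gamma\jap\ell^{-\tau}$ for all non--trivial invariant $w$--principal monomials with $|m|\leq M$.
\end{definition}
Let $M\geq6$. For $q=3,\dots,M$ in turn, let $F$ be the sum of the non--trivial $w$--principal terms of degree $q$, and apply the flow of $\cS F$. In the Lie series we replace $\{N,\cS F\}$ by $-F$. This is correct near every parameter at which $w$ is non--resonant with constant $\gamma$. On a smaller domain, Lemmas \ref{alg} and \ref{homol} give a map $\Phi_w$ with
\begin{equation}\label{bnf}
(N+R)\circ\Phi_w=N+Z+R'+R''
\end{equation}
near those parameters. Here $Z$ consists of trivial monomials divisible by $I=|z_w|^2$, $R'$ has no $w$--principal monomials, and $R''$ has degree $>M$. We write
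\[
N+Z=Z_0(I)+\sum_i\big(|v_i|^2+\tilde\mu_{v_i}(I)\big)y_i+\sum_{k\in S^c\setminus\{w\}}\big(|k|^2+\tilde\mu_k(I)\big)|z_k|^2
\]
and $\tilde\mu_w=Z_0'-|w|^2$. The $\tilde\mu_k$ are polynomials in $I$:
\[
\tilde\mu_k=\mu_k+A_{kw}I+O(I^2),\qquad k\in\Z^d.
\]
Their coefficients up to $I^2$ do not depend on $M$. We record two further facts. The cubic generator does not contain $y$, so $U\circ\Phi_w-U$ has degree $\geq2$. The Taylor coefficients of degree $\leq M$ of $Z$, $R'$ and $U\circ\Phi_w$ are bounded in $C^3$ by $Ce^{-s|\ell|/2}$, where $C$ depends on $\gamma$ and $M$ but {\em not on $w$}.

We need a formula for $A_{hv}$, when $v$ is non--resonant and $h\in S^c\setminus\{v\}$. Let $R_q$ be the part of $R$ of degree $q$, and let $[\,\cdot\,]$ denote the coefficient of $|z_hz_v|^2$. The only monomials of $R_3$ whose brackets can contribute to this coefficient are
\begin{equation}\label{three}
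e^{\ii\ell\cdot\theta}z_h^\pm z_v^\pm z_k^\pm,\qquad e^{\ii\ell\cdot\theta}|z_h|^2z_k^\pm,\qquad e^{\ii\ell\cdot\theta}|z_v|^2z_k^\pm .
\end{equation}
Their number is bounded for each $\ell$. Let $\chi$ solve $\{N,\chi\}=-R_3$ on these monomials. Since $[\{N,\cdot\}]=0$, the Jacobi identity shows that $[\{\{N,F\},G\}]$ is symmetric in $F,G$. Using this symmetry for the terms of \eqref{three} which $\Phi_v$ does not remove, we obtain
\begin{equation}\label{Ahv}
A_{hv}=\big[R_4+\tfrac12\{R_3,\chi\}\big]=[R_4]+\sum_\fm c_\fm\frac{R_\fm R_{\fm'}}{D_\fm}.
\end{equation}
Here $\fm$ runs over \eqref{three}, $\fm\fm'=|z_hz_vz_k|^2$, $R_\fm$ is the coefficient of $\fm$, and the $c_\fm$ are bounded numerical factors.

The expression \eqref{Ahv} is unchanged by the flow of an invariant $G$ of degree $\geq3$ whose cubic part $G_3$ does not contain $y$. Indeed $R_3$ becomes $R_3+\{N,G_3\}$, $\chi$ becomes $\chi-G_3$, and $[R_4]$ increases by $[\{R_3+\frac12\{N,G_3\},G_3\}]$. The total change is $\frac12[\{R_3,G_3\}+\{\{N,G_3\},\chi\}]=0$.

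\section{The arithmetic constraints}\label{arith}
A unit vector $\se$ is {\em Diophantine} if $|\se\cdot b|\geq c|b|^{-d}$ for some $c>0$ and all $b\in\Z^d\setminus0$. Almost all unit vectors are Diophantine.

Consider the countably many lists $(m,a,c,p,b)\in(\Z\setminus0)\times\Z^2\times(\Z^d)^2$ for which the polynomial
\[
P(\zeta)=(m-1)|b|^2\zeta^2+2(mc-b\cdot p)\zeta+ma-|p|^2
\]
is not zero. For each list we fix an integer $\zeta$ with $P(\zeta)\neq0$, and a prime $\mathsf p$ which does not divide $mP(\zeta)$. We take distinct primes for distinct lists.

\begin{definition}
A sequence of sites $v$ is {\em remote}, with Diophantine direction $\se$, if $|v|\to\infty$, $\big|v/|v|-\se\big|\leq|v|^{-1/2}$, and each of the congruences
\begin{equation}\label{cong}
mv-p\equiv\zeta b\pmod{\mathsf p}
\end{equation}
holds for all but finitely many terms.
\end{definition}
By the Chinese remainder theorem there are remote sequences in every Diophantine direction. Subsequences of remote sequences are remote. For large $v$ we have
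\begin{equation}\label{dio}
|v\cdot b|\geq c|v||b|^{-d}\quad\text{for }0<|b|\leq|v|^{1/(2d+3)},
\end{equation}
and in particular $v\to\fg$.

\begin{lemma}\label{black}
Fix $m\neq0$, $a$ and $p$. Suppose that along a remote sequence there are $h,k\in\Z^d$ with
\[
k=h+mv-p,\qquad|k|^2-|h|^2=m|v|^2-a,\qquad h\to\fh,\quad k\to\fk .
\]
Then $ma=|p|^2$. If $\fh\neq\fg$, then $m=1$ and $p\in\fh$. If $\fk\neq\fg$, then $m=-1$ and $-p\in\fk$.
\end{lemma}
\begin{proof}
With $v'=mv-p$ we have $2m\,h\cdot v'+m|v'|^2-|v'+p|^2+ma=0$. Let $b\in\Lambda_\fh$ and $c=\fh\cdot b$. If the corresponding $P$ were not zero, \eqref{cong} would give $P(\zeta)\equiv0\pmod{\mathsf p}$, which is false. So $P=0$. Taking $b=0$ gives the first claim, and taking $b\neq0$ the second. For the third, exchange $h,k$ and change the signs of $m,a,p$.
\end{proof}

\begin{constraint}\label{co3}
$J(\nu\cdot\ell-\mu_\fh-\mu_\fk)\neq0$ whenever $\eta(\ell)$ is odd and $\fh,\fk\in X_+$.
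\end{constraint}

\begin{proposition}\label{farnr}
Assume Constraints \ref{co2} and \ref{co3}. For every $M$ there is $\gamma>0$ such that, in any remote sequence, all but finitely many terms are non--resonant of order $M$ with constant $\gamma$.
\end{proposition}
\begin{proof}
For $m=0$ we use the Melnikov conditions, and for $|\ell|\geq L$ we use (T1). There remain finitely many pairs $(\ell,m)$, with $m\neq0$. Fix one of them. It suffices to show that every finite limit of its divisors, along a remote sequence, lies in one of the sets
\[
\Z\setminus0,\qquad\Z\pm\nu\cdot\ell'\ \ (\ell'\neq0),\qquad\Z\pm\{\nu\cdot\ell'-\mu_\fh-\mu_\fk:\fh,\fk\in X_+\}\ \ (\eta(\ell')=1),
\]
where $\ell'=\pm\ell$. Indeed these sets are closed, and they do not contain $0$, by (T2), (b) and Constraint \ref{co3}.

We may assume that the part of $D$ coming from the squares $|\cdot|^2$ is constant, and that the normal indices $h,k\neq v$ converge to $\fh,\fk$. Recall that $\mu_v\to\mu_\fg=0$. There is at least one such index, since $mv+\pi\ell\neq0$. Up to sign we have three cases.

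{\it One index:} $D=\omega\cdot\ell+m\Omega_v-\Omega_k$, with $k=mv+\pi\ell$. Boundedness forces $m=1$ and $\pi\ell=0$. Then $k=v$, which is excluded.

{\it Opposite signs:} $D=m\Omega_v+\Omega_h-\Omega_k-\omega\cdot\ell$, with $\eta(\ell)=m>0$. We apply Lemma \ref{black} with $p=\pi\ell$ and get $\fk=\fg$. If also $\fh=\fg$, the limit lies in the second set. Otherwise $m=1$ and $p\in\fh$. We cannot have $\fh=\{p\}$, since $k\neq v$. So $\fh\in X_+$ and the limit lies in the third set.

{\it Equal signs:} $D=\omega\cdot\ell+m\Omega_v-\Omega_h-\Omega_k$, with $h+k=mv+\pi\ell$ and $\eta(\ell)=2-m$. Then $|h-k|^2=(2m-m^2)|v|^2+O(|v|)$, so $m$ is $1$ or $2$. Let $m=1$. If $h$ were constant, boundedness of $|k|^2-|v|^2$ would force $k=v$; the same holds with $h,k$ exchanged. So $\fh,\fk\in X_+$ and the limit lies in the third set. Let $m=2$. Then $h,k=v+O(|v|^{1/2})$ tend to $\fg$. If $\ell\neq0$ the limit lies in the second set. If $\ell=0$ it is the non--zero integer $2|h-v|^2$.
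\end{proof}

So $A_{kv}$ is defined along remote sequences, and bounded in $C^3$ uniformly in $k$ and $v$. We set
\[
\Theta=\sup_{\text{remote sequences}}\ \limsup_v\ \sup_{|h|\geq|v|^2}\dist(A_{hv},4\Z).
\]
\begin{constraint}\label{co4}$\Theta<1/2$.\end{constraint}
\begin{definition}
A marked normal form is {\em good} if it satisfies Constraints \ref{co1}--\ref{co4}.
\end{definition}

\begin{lemma}\label{basegood}
The normal form of \S\ref{plane} is good, with $\Theta=0$.
\end{lemma}
\begin{proof}
The first two constraints are obvious. The third holds because $\nu=-\kappa\xi$ and $\mu_\fh=0$ on $X_+$. In \eqref{three} only the first type of monomial occurs, and $h,v,k$ all tend to infinity. Since $t_k\to0$, up to $o(1)$ we may read the coefficients directly from $-\frac\kappa2\LL^2+\frac\kappa2\sum_{b\neq0}|\rho_b|^2$. This gives $[R_4]\to-\kappa+\kappa=0$. Up to conjugation, the monomials whose divisor can stay bounded are $e^{-\ii\theta}z_hz_v\bar z_{h+v}$ and $e^{\ii\theta}z_h\bar z_v\bar z_{h-v}$. Their coefficients tend to $2\kappa\sqrt\xi$, so
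\[
A_{hv}=\frac{4\xi}{\kappa\xi-2h\cdot v}+\frac{4\xi}{-\kappa\xi+2(h-v)\cdot v}+o(1).
\]
By the first claim of Lemma \ref{black}, with $m=1$ and $p=0$, the only possible finite limit of $h\cdot v$ or of $(h-v)\cdot v$ is $0$. So the limit points of $A_{hv}$ belong to $\{0,\pm4\}$.
\end{proof}

\section{Adding a tangential site}\label{add}
Consider a good normal form and a site $w\in S^c$. In the notation of \S\ref{birk}, put $\tilde\nu=(\tilde\mu_{v_1},\dots,\tilde\mu_{v_n},\tilde\mu_w)$. Let $\tilde J$ denote the first and second derivatives in $(\xi,I)$ at $(\xi^*,0)$.

\begin{definition}
The site $w$ is {\em admissible} if the following hold for some $M\geq M_0$, where $M_0=M_0(n,d)\geq6$ is fixed in the proof below.
\begin{enumerate}
\item[(A1)] $w$ is non--resonant of order $M$.
\item[(A2)] The $\tilde J\tilde\nu_i$ are linearly independent, and $|\tilde J(\tilde\nu\cdot\tilde\ell)|\geq4\sup_k|\tilde J\tilde\mu_k|$ for all $\tilde\ell\in\Z^{n+1}$ with $|\tilde\ell|>M$.
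\item[(A3)] $\nu\cdot\ell+m\mu_w-\mu_\fh\notin\Z$ whenever $\eta(\ell)+m=1$, $|m|\leq M$, $\fh\in X_+$ and $\pi\ell+mw\in\fh$.
\item[(A4)] $\tilde J(\tilde\nu\cdot\tilde\ell-\tilde\mu_\fh-\tilde\mu_\fk)\neq0$ whenever $\eta(\tilde\ell)$ is odd and $\fh,\fk\in X_+$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{open}
Let $w$ be admissible. For all small $\e>0$ there is a good normal form on $S\cup\{w\}$, with marked point $\xi^+$, such that as $\e\to0$:
\begin{enumerate}
\item[i)] $\xi^+\to(\xi^*,0)$;
\item[ii)] the derivatives of order $\leq2$ of the new $\mu^+_k$ in $(\xi,I,\lambda)$, at the marked point, tend to those of $\tilde\mu_k$ at $(\xi^*,0,0)$, uniformly in $k$;
\item[iii)] $\Psi^+\to\Psi$ in $C^1(\T^{n+1};\mathcal A_\alpha)$, and $E^+\to E$ in norm, uniformly in $\vartheta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Constants may depend on the given normal form, on $w$ and on $M$, but not on $\e$.

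\smallskip
{\it The new variables.} By (A1), (T1) and continuity for $|\ell|<L$, the point $\xi^*$ is a density point of the set $\cK_0\subset\cK$ where $w$ is non--resonant of order $M$ with a suitable fixed constant. We use this constant in \eqref{bnf}. Let $B^+$ be the product of the cube of side $\e$ centered at $\xi^*$ and of the interval $\e\leq I\leq2\e$. The part of $B^+$ lying over $\cK_0$ has measure at least $\e^{n+1}/2$.

Substitute $z_w=\sqrt{I+y_{n+1}}\,e^{\ii\theta_{n+1}}$ and use the radius $r=\e$. In the norms each factor $z_w^\pm$ now counts for $C\sqrt\e$, and the three derivatives in $I$ cost $C\e^{-3}$. The principal part of $N+Z$ is a constant plus the Hamiltonian \eqref{N} with frequencies $\tilde\mu_k(I)$. The rest of $Z$ has bounded norm. The series $R'$ has no principal monomials. Its norm is bounded, because it has degree $\geq3$ in the variables other than $z_w$. Finally $R''$ has norm at most $\epsilon:=C\e^{M/2-3}$.

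\smallskip
{\it The KAM step.} Let $\tau^+=\tau(n+1,d)$ and $\gamma=\e^{(n+2)/c}$, with the exponent $c$ of Lemma \ref{meas}. We fix $M_0$ so large that, for small $\e$, Proposition \ref{kam} applies with $P=R''$ and $\epsilon^{1/2}\leq\gamma\e^{10}$. It gives a map $\Phi_\infty$, a remainder $R^+$, and frequencies with $\mu_k^+-\tilde\mu_k\to0$ in $C^3$, uniformly in $k$. We let $\Phi^+$ be the composition of $\Phi$, $\Phi_w$, the substitution and $\Phi_\infty$. Conditions (a) and (c) of Definition \ref{defnf} hold by construction, and (b) follows from (A2).

Let $\cK^+$ be the set of points of $B^+$, lying over $\cK_0$, at which
\begin{equation}\label{newmel}
\dist\Big(\nu^+\cdot\tilde\ell+\sum_{i=1}^3m_i\mu^+_{h_i},\Z\Big)\geq\gamma|\tilde\ell|^{-\tau^+}\quad\text{for }|\tilde\ell|>M,\ m_i\in\{0,\pm1\},\ h_i\in\Z^d.
\end{equation}
By (A2), Lemma \ref{meas} applies with constants independent of $\e$. So we remove a measure $O(\e^{n+2})$, and $\cK^+$ has positive measure. For $|\tilde\ell|\leq M$ the new Melnikov divisors differ by $O(\e)$ from those in (A1). Hence the Melnikov conditions hold on $\cK^+$ with constant $\gamma$, and (d) follows. We let $\xi^+$ be any typical point of $\cK^+$.

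Items i) and ii) are now clear. Recall that $U\circ\Phi_w-U$ has degree $\geq2$, and note that $\Phi_\infty$ changes this series by $O(\e^7)$. Therefore, at $y=z=0$,
\[
U^+=U+\sqrt I\big(e^{\ii\theta_{n+1}}\partial_{z_w}U+e^{-\ii\theta_{n+1}}\partial_{\bar z_w}U\big)+O(\e),\qquad\partial_{z_k^\pm}U^+=\partial_{z_k^\pm}U+O(\sqrt\e).
\]
The errors are uniform in $k$, for the weighted $\ell^1$ norm of the Fourier coefficients in the angles. This gives iii). Constraints \ref{co1} and \ref{co2} follow from ii) and iii). Constraint \ref{co3} follows from (A2) when $|\tilde\ell|>M$, and otherwise from (A4) and the compactness of $X_+$.

\smallskip
{\it Constraint \ref{co4}.} We compare Formula \eqref{Ahv} for the new normal form with the same formula for \eqref{bnf}. We have seen that the latter equals $A_{hv}$. The index $k=w$ does not occur in it, because the corresponding monomials were removed.

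Write $\tilde\ell=(\ell,m)$. For each monomial \eqref{three} of the new normal form, let $D^+$ be its divisor, and let $D$ be the same combination of the old frequencies at $\xi^*$. We claim that there is $c>0$ such that, along any remote sequence and for $v$ large,
\begin{equation}\label{claim}
|D|\geq c\jap\ell^{-\tau}\qquad\text{if }|m|\leq M,\ |h|\geq|v|^2.
\end{equation}
For the last two types in \eqref{three} this is (A1). For the first type and $|\ell|\geq L$ it is (T1). Fix one of the remaining pairs $(\ell,m)$. If $z_h$ and $z_k$ carry the same sign, then $|D|\to\infty$. Otherwise, up to signs and to an exchange of $h,k$,
\[
D=\Omega_v+\Omega_h-\Omega_k-\omega\cdot\ell-m\Omega_w,\qquad\eta(\ell)+m=1,
\]
with $|h|,|k|\to\infty$. By Lemma \ref{black} every finite limit of $D$ lies in $\Z+\mu_\fh-\nu\cdot\ell-m\mu_w$, for some $\fh\in X_+$ containing $\pi\ell+mw$. These $\fh$ form a compact set, so (A3) proves the claim.

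Let $R^+_\fm$ be the coefficient of a monomial of degree $3$ or $4$ not containing $y$. Up to a factor $Ce^{-s'|\tilde\ell|}$, with $s'>0$ fixed, we have the following bounds, uniformly in the indices. For $m=0$, $R^+_\fm$ differs from the coefficient in \eqref{bnf} at $\xi^*$ by at most $\e$. For $m\neq0$ it is at most $\sqrt\e$. For $|m|>M$ it is at most $\gamma\e$.

By \eqref{newmel}, the terms of the new sum with $|m|>M$ or $|\ell|>\log^2\e$ contribute $o(1)$ as $\e\to0$. By \eqref{claim}, so do the terms of the old sum with $|\ell|>\log^2\e$. For all other terms $D^+=D+O(\e\log^2\e)=D(1+o(1))$. Among them, those with $m\neq0$ contribute $O(\e)$, and those with $m=0$ reproduce the old sum up to $o(1)$. None of these bounds depends on the remote sequence. So $\Theta^+\leq\Theta+o(1)<1/2$.
\end{proof}

\section{Asymptotics of the frequencies}\label{asy}
In this section we fix a good normal form and a remote sequence with direction $\se$. We put $\varpi_b=|b|^2/(\se\cdot b)^2$. For $a\in\Z^d\setminus0$ we denote by $\mathbf 1_a$ the indicator function of the non--zero lattice points of the line $\R a$.

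\begin{proposition}\label{asym}
Fix $\fh\in X$ and $p\in\Z^d$. The following statements hold along the sequence. Items ii), iii) and iv) hold also after differentiating once in $\xi$.
\begin{enumerate}
\item[i)] Uniformly over the $\fk\in X_+$ which contain $v$,
\[
|v|^2(\mu_v-\mu_\fk)=\sum_{b\notin\Lambda_\fk}\varpi_b\av{|\rho_b|^2}-\tfrac12\av{|u|^4}+o(1),\qquad u=\Psi(\theta).
\]
\item[ii)] The numbers $\partial_{W_b}\mu_\fh$ decay exponentially in $b$. Unless $\fh$ is a line parallel to $a$, we have $\partial_W\mu_\fh[\mathbf 1_a]=\sum_b\mathbf 1_a(b)\,\partial_{W_b}\mu_\fh$.
\item[iii)] $\limsup\big||v|^2A_{\fh v}-\sum_{b\neq0}\varpi_b\,\partial_{W_b}\mu_\fh\big|\leq C$, where $C$ does not depend on the sequence or on its direction.
\item[iv)] $A_{vv}\to-\kappa$.
\item[v)] $\partial_WA_{\fh v}[\mathbf 1_{v-p}]\to2\,\partial_{V_p}\mu_\fh$.
\end{enumerate}
\end{proposition}

We shall read off the $A_{kv}$ from \eqref{flo}, by allowing amplitudes which are nilpotent.

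\subsection{A high frequency expansion}
Let $\cR$ be a finite dimensional commutative algebra, the sum of $\CC$ and of a nilpotent ideal. We consider $\cR$--valued functions of $x$ and of finitely many angles, depending on $v$. The symbols $O,o$ refer to each $C^q$ norm. We write $\Pi_0$ for the average in $x$.

\begin{lemma}\label{wkb}
Let $f,g,\cV,\cW,\cW^*$ and the $\cR$--valued constants $\mu,\omega$ be $O(1)$, and satisfy \eqref{flo} with $k=v$ up to errors $O(|v|^{-3})$. Assume that $\Pi_0\cV=0$ and that the scalar part of $\av f$ has modulus at least $\frac12$. Assume also that the scalar part of $\omega$ is independent of $v$, and is not orthogonal to any non--zero Fourier index of $\Pi_0f$. Then $f=\av f+o(1)$, $g=o(1)$ and
\[
|v|^2\mu=\tfrac14\sum_{b\neq0}\varpi_b\av{\cV_b\cV_{-b}}-\tfrac12\av{\cW\cW^*}+o(1).
\]
\end{lemma}
\begin{proof}
Put $\epsilon=|v|^{-1}$. In a function which is $O(1)$, the frequencies $|b|>|v|^{1/(2d+3)}$ contribute less than any power of $\epsilon$. By \eqref{dio}, inverting $v\cdot\nabla$ on the other non--zero frequencies gains a factor $\epsilon$.

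The second equation gives successively $g=O(\epsilon)$, $g=O(\epsilon^2)$ and $g=-\frac12\epsilon^2\cW^*f+O(\epsilon^3)$. Let $\phi=O(\epsilon)$, with $\Pi_0\phi=0$, solve $2v\cdot\nabla\phi=-\cV$ on the frequencies covered by \eqref{dio} and vanish on the others. Then $F=e^{-\ii\phi}f$ satisfies
\[
(\partial+\mu+2\ii v\cdot\nabla+\Delta)F+2\ii\nabla\phi\cdot\nabla F+\ii(\partial\phi+\Delta\phi)F=QF+O(\epsilon^3),
\]
where $Q=\nabla\phi\cdot\nabla\phi-\frac12\epsilon^2\cW\cW^*=O(\epsilon^2)$. Applying $1-\Pi_0$ we get first $F-\Pi_0F=O(\epsilon)$, and then $F-\Pi_0F=O(\epsilon^2)$. Applying $\Pi_0$ we get
\[
(\partial+\mu)\Pi_0F=\Pi_0Q\,\Pi_0F+O(\epsilon^3).
\]
The average of this identity gives $\mu=O(\epsilon^2)$, hence $\partial\Pi_0f=o(1)$. So each non--constant Fourier coefficient of $\Pi_0f$ tends to zero, and $f=\av f+o(1)$. Averaging again, $\mu=\av Q+o(\epsilon^2)$. The formula follows from \eqref{dio} by dominated convergence.
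\end{proof}

\subsection{Solutions with nilpotent amplitudes}
We use the coordinates \eqref{bnf} with $w=v$ and $M=6$, and we treat conjugate variables as independent. Let $k\neq v$, let $\cR=\CC[\sfc,\bar\sfc]/(\sfc^2,\bar\sfc^2)$, and let $\sa$ be a further variable with $\sa^2=0$. If $k=v_i$, put $y_i=\sfc\bar\sfc$. If $k\in S^c$, put $z_k=\sfc e^{\ii\psi}$ and $\bar z_k=\bar\sfc e^{-\ii\psi}$, where $\psi$ is a new angle with $\dot\psi=-\Omega_k$. In both cases put
\[
z_v=\sa e^{-\ii(|v|^2+\mu)t},\qquad\bar z_v=0,\qquad\mu=\mu_v+\sfc\bar\sfc A_{kv},
\]
and let the other components of $y,z$ vanish.

The series $R'$ has degree $\geq3$ in the variables other than $z_v^\pm$, and $R''$ plays no role. So the equations for $y$ and $z_v^\pm$ are satisfied. The equations for $\theta$ and for the other $z^\pm_{k'}$ have errors which are multiples of $\sfc\bar\sfc$. We cancel them by corrections which are again multiples of $\sfc\bar\sfc$, and which therefore create no new errors. The divisors involved are $\omega\cdot\ell+m\Omega_v$ and $\omega\cdot\ell+m\Omega_v\pm\Omega_{k'}$, with $m=0,1$. They are controlled by Proposition \ref{farnr}, except for $\ell=m=0$ in the equation for $\theta$. That term is absorbed by adding to $\omega$ a bounded multiple of $\sfc\bar\sfc$.

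The image of this solution under $\Phi\circ\Phi_v$ has the form
\[
(u,\bar u)+\sa\,e^{\ii(v\cdot x-(|v|^2+\mu)t)}(f,g).
\]
Its mass is a constant of $\cR$. Hence $f,g$ satisfy \eqref{flo} over $\cR$, with $v$ in place of $k$, where $\partial$ now acts also on $\psi$. Each of $u,\bar u,f,g$ is a combination of $1$ and $\sfc\bar\sfc$ (the {\em even part}) and of $\sfc e^{\ii(\psi+k\cdot x)}$ and $\bar\sfc e^{-\ii(\psi+k\cdot x)}$ (the {\em odd part}). The coefficients are series in $e^{\ii(\ell\cdot\theta+\pi\ell\cdot x)}$, whose terms are bounded by $Ce^{-s'|\ell|}$. For large $v$, the constants $C,s'$ do not depend on $v$, on $k$, or on the remote sequence.

To obtain first derivatives in the parameters, we add to $(\xi^*,0)$ an increment of square zero and enlarge $\cR$ accordingly. This is allowed by (d), and it does not affect the arguments below.

Finally we differentiate in $\lambda$ the conjugacy given by $\Phi\circ\Phi_v$. The actions of the basic cycles do not depend on $\lambda$. So the $\lambda$--derivative of this map is the Hamiltonian vector field of a single valued function. Its contribution to the derivative of the conjugacy is the time derivative of that function, up to sign, and has zero average on our solution. Setting $\sa=0$ we get
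\begin{equation}\label{hf}
\partial_\lambda\mu_k=\text{the coefficient of $\sfc\bar\sfc$ in }\av{(\partial_\lambda H_\lambda)(u,\bar u)}.
\end{equation}
By (d) this identity can be differentiated once in $\xi$.

\subsection{Proof of Proposition \ref{asym}}
i) Apply Lemma \ref{wkb} to \eqref{flo} with $\cR=\CC$. Its last assumption follows, here and below, from the Melnikov conditions. Since $\cV_b=2\kappa\rho_b$, we get
\[
|v|^2\mu_v=\sum_{b\neq0}\varpi_b\av{|\rho_b|^2}-\tfrac12\av{|u|^4}+o(1).
\]
Now let $\fk\in X_+$ contain $v$, and let $k\to\fk$ in \eqref{flo}. As in Lemma \ref{mug}, $g\to0$, and $f_\ell\to0$ unless $\pi\ell\in\Lambda_\fk$. In the latter case $k\cdot\pi\ell\to v\cdot\pi\ell$. So the limit solves \eqref{flo} with $k=v$, $\mu=\mu_\fk$, $\cW=\cW^*=0$, and with $\cV$ restricted to the frequencies in $\Lambda_\fk$. Lemma \ref{wkb} applies for any choice of $\fk=\fk(v)$. We subtract the two expansions.

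\smallskip
ii) For $\fh=k\in\Z^d$ this follows from \eqref{hf}, since $\partial_{W_b}H_\lambda=\rho_b\rho_{-b}$. Let $k\to\fh\in X_+$. The odd part of $\rho$ has frequencies $\pm k+\pi\ell$, so its contribution to any fixed $\rho_b$ tends to zero. The same holds for its total contribution on the line $\R a$, because the distance of $k$ from this line tends to infinity. Only the even parts remain, and they decay exponentially in $b$.

\smallskip
iii) For $\fh=k\in\Z^d$, apply Lemma \ref{wkb} to the solution above, take the coefficient of $\sfc\bar\sfc$, and use \eqref{hf}. The term $\av{\cW\cW^*}$ is bounded independently of the sequence.

For $\fh\in X_+$, we first let $k\to\fh$ with $v$ fixed. In \eqref{flo} the $\ell$--th coefficients of the odd parts of $f,g$ are multiplied by
\[
\pm2k\cdot(v+\pi\ell)+O_{v,\ell}(1)\qquad\text{or}\qquad-2|k|^2+O_{v,\ell}(|k|),
\]
and the right hand sides are bounded. So these coefficients tend to zero unless $v+\pi\ell\in\Lambda_\fh$. There is a fixed non--zero integer vector orthogonal to $\Lambda_\fh$, so by \eqref{dio} this requires $|\ell|\geq c|v|$. Thus in the limit the odd parts of $f,g$ are exponentially small in $|v|$. The even parts therefore satisfy \eqref{flo}, with the even parts of $\cV,\cW,\cW^*$, up to exponentially small errors. We conclude as before.

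\smallskip
iv) We use instead the solution $z_v=\sa e^{\ii\psi}$, $\bar z_v=\bar\sa e^{-\ii\psi}$, with the other components of $y,z$ equal to zero, modulo terms of degree $4$ in $\sa,\bar\sa$. The frequency of $\psi$ is $|v|^2+\mu$, with $\mu=\mu_v+\sa\bar\sa A_{vv}$. Its image solves $\ii u_t+\Delta u=\kappa(u\bar u-2\LL)u$. The left hand side multiplies the coefficient of $e^{\ii(\ell\cdot\theta+m\psi)}$ by $m|v|^2-|mv+\pi\ell|^2+O_\ell(1)$. This tends to infinity unless $m=0$, or $m=1$ and $\pi\ell=0$. So, at the level of coefficients,
\[
u=u'+\sa F(\theta)e^{\ii(\psi+v\cdot x)}+o(1),\qquad\LL=\Pi_0(u'\bar u')+\sa\bar\sa F\bar F+o(1),
\]
where $u'$ does not depend on $\psi$. The part of the equation with $m=1$, $\pi\ell=0$ is
\[
(\partial+\mu)F=\kappa\big(2\Pi_0(u'\bar u')+\sa\bar\sa F\bar F-2\LL\big)F+o(1)=-\kappa\,\sa\bar\sa F^2\bar F+o(1).
\]
Modulo $\sa\bar\sa$ we have $F=\av f+o(1)$, by Lemma \ref{wkb}. Also $|\av f|^2\to1$, since $\int(|f|^2-|g|^2)dx=1$. We average, use $\mu_v\to0$, and take the coefficient of $\sa\bar\sa$.

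\smallskip
v) Take $W=\mathsf w\mathbf 1_{v-p}$ with $\mathsf w^2=0$, and let $P$ be the Fourier multiplier $\mathbf 1_{v-p}$. The non--linearity acquires the term $2\mathsf w(P\rho)u$. So the right hand side of the first equation \eqref{flo} acquires
\[
2\mathsf w\Big((P\rho)f+u\,e^{-\ii v\cdot x}P\big(e^{\ii v\cdot x}(\bar uf+ug)\big)\Big),
\]
and that of the second a similar bounded term. As before, $g=o(1)$ and $f=\Pi_0f+o(1)$. Modulo $\mathsf w$, Lemma \ref{wkb} gives $f=\av f+o(1)$.

Let first $\fh=k\in\Z^d$. For large $v$, a fixed $b\neq0$ is not parallel to $v-p$, and for fixed $b$ the vector $v+b$ is parallel to $v-p$ only if $b=-p$. So the new term equals $2\mathsf w\,u\,e^{-\ii p\cdot x}\bar u_p\av f+o(1)$. Averaging gives $\mu=2\mathsf w\av{u_p\bar u_p}+o(1)$. We take the coefficient of $\mathsf w\sfc\bar\sfc$ and use \eqref{hf}.

If $\fh\in X_+$, then for large $v$ it is not a line parallel to $v-p$. So $P$ annihilates all odd parts in the limit $k\to\fh$. As in iii), the same computation applies to the even parts.\qed

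\section{Relations}\label{rel}
\subsection{Remote sites are admissible}
We keep a good normal form. A Diophantine direction $\se$ is {\em regular} if, for every primitive subgroup $\Lambda\neq\Z^d$,
\begin{equation}\label{reg}
\sum_{b\notin\Lambda}\varpi_b\av{|\rho_b|^2}\neq\tfrac12\av{|u|^4}.
\end{equation}
The indicator functions of these subgroups form a compact set for pointwise convergence. So the difference of the two sides is then bounded away from zero.

\begin{lemma}\label{aereg}
Almost every direction is regular.
\end{lemma}
\begin{proof}
Fix $\Lambda$ and put $c=\frac12\av{|u|^4}>0$. For $\se\in\R^d$ consider the homogeneous function $G(\se)=\sum_{b\notin\Lambda}\varpi_b\av{|\rho_b|^2}-c|\se|^{-2}$. The coefficients decay exponentially. Cutting off each term near its pole, we see that on each set $\{\se:|\se\cdot b|\geq\gamma|b|^{-d}\ \forall b\neq0\}$ the function $G$ agrees with a smooth function, whose derivatives are obtained term by term. Hence $\Delta G=0$ at almost every zero of $G$. But $\Delta\varpi_b=6\varpi_b^2\geq6\varpi_b|\se|^{-2}$ and $\Delta|\se|^{-2}=(8-2d)|\se|^{-4}$. So at a zero of $G$ we have $\Delta G\geq(2d-2)c|\se|^{-4}>0$. Thus the zeros form a null set.
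\end{proof}

\begin{proposition}\label{faradm}
In a remote sequence with regular direction, all but finitely many terms are admissible.
\end{proposition}
\begin{proof}
We have $J\mu_v\to0$ by Lemma \ref{mug}, and $A_{v_iv}\to0$, $A_{vv}\to-\kappa$ by Proposition \ref{asym}. So for $(c,c')\in\R^n\times\R$ the vector $\tilde J(\tilde\nu\cdot(c,c'))$ has, among its components, $J(\nu\cdot c)$ and $-\kappa c'$, up to $o(|c|+|c'|)$. Thus the $\tilde J\tilde\nu_i$ are independent, uniformly in $v$. By Proposition \ref{farnr} with $M=6$, $\sup_k|\tilde J\tilde\mu_k|$ is bounded uniformly in $v$. So (A2) holds for some $M\geq M_0$ independent of $v$. We fix this $M$. Proposition \ref{farnr} gives (A1).

In (A3), by (T1), we need only consider finitely many $(\ell,m)$. For $m=0$ we use Constraint \ref{co3} with $\fk=\fg$, and (T2). For $m\neq0$, any $\fh$ containing $\pi\ell+mv$ tends to $\fg$, so the expression tends to $\nu\cdot\ell$. This is not an integer if $\ell\neq0$. If $\ell=0$, then $m=1$ and the expression is $\mu_v-\mu_\fh$ with $v\in\fh$. It tends to zero, and it is non--zero by Proposition \ref{asym} i) and \eqref{reg}.

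Suppose that (A4) fails along a subsequence. By (A2) we may assume that $\tilde\ell=(\ell,m)$ is fixed, while $\fh,\fk$ may vary. The vanishing of the derivative in $I$ gives
\[
-\kappa m=A_{\fh v}+A_{\fk v}+o(1).
\]
So $\dist(m,4\Z)\leq2\Theta+o(1)<1$. Hence $m$ is even and $\eta(\ell)$ is odd. The vanishing of the derivatives in $\xi$ gives $J(\nu\cdot\ell-\mu_\fh-\mu_\fk)\to0$. Since $X_+$ is compact, this contradicts Constraint \ref{co3}.
\end{proof}

For each large $v$ in such a sequence we apply Proposition \ref{open}, with any $\e=\e(v)$ so small that the errors in its item ii) are at most $|v|^{-3}$. We call the resulting good normal forms {\em remote extensions}.

\subsection{Breaking one relation}
Fix $j\in S^c$. A {\em type} is a list $\ft=(m,\sigma,\sigma',\fh,\fk)$ with $m\in\Z\setminus0$, $\sigma,\sigma'=\pm1$ and $\fh,\fk\in X\setminus\{j\}$. Its {\em dimension} is $\dim\fh+\dim\fk$. We set
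\[
F_\ft=m\mu_j+\sigma\mu_\fh+\sigma'\mu_\fk .
\]
\begin{definition}
The type $\ft$ is a {\em relation} if $J(F_\ft+c\cdot\nu)=0$ for some $c\in\R^n$. By (b), the vector $c$ of {\em coefficients} is unique.
\end{definition}
The type $\ft_0=(1,+,+,\fg,\fg)$ is a relation exactly when $J\mu_j$ lies in the span of the $J\nu_i$.

\begin{lemma}\label{semi}
Consider a sequence of remote extensions, and in each of them a relation $\ft$ with coefficients $(c,c')\in\R^n\times\R$. Assume that $m$ is constant, or that $\ft_0$ is not a relation of the given normal form. Then $m,c,c'$ are bounded, and every limit point of $(\ft,c)$ is a relation of the given normal form with its coefficients. If $\ft$ is constant, then $c'=O(|v|^{-2})$.
\end{lemma}
\begin{proof}
The derivative in $I$ and the derivatives in $\xi$ give
\begin{gather*}
c'A_{vv}+\sum c_iA_{v_iv}+mA_{jv}+\sigma A_{\fh v}+\sigma'A_{\fk v}=O(\varrho),\\
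J(F_\ft+c\cdot\nu)+c'J\mu_v=O(\varrho),
\end{gather*}
where $\varrho=(|m|+|c|+|c'|)|v|^{-3}$. By Proposition \ref{asym}, the first identity gives $|c'|\leq C+o(|m|+|c|)$. The second then gives $J(F_\ft+c\cdot\nu)=o(|m|+|c|)$. The vectors $J\mu_\fh,J\mu_\fk$ are bounded. So linear independence shows, under either assumption, that $m$ and $c$ are bounded, and we can pass to the limit. The last claim follows from the first identity and Proposition \ref{asym} iii), iv).
\end{proof}
In particular, a type which is not a relation does not become one in a remote extension with $v$ large.

\begin{lemma}\label{pole}
Let $g_b$, $b\in\Z^d\setminus0$, decay exponentially, and suppose that $\sum_b\mathbf 1_a(b)g_b\neq0$ for some $a$. Then $\se\mapsto\sum\varpi_bg_b$ is not essentially bounded on the unit sphere.
\end{lemma}
\begin{proof}
By homogeneity we may work on the set of vectors $\se=\se'+ta/|a|$ with $\se'\perp a$, $1\leq|\se'|\leq2$ and $|t|\leq\delta$. There the sum of the terms with $b$ parallel to $a$ has modulus at least $c\delta^{-2}$. For any other $b$, the component orthogonal to $a$ has length at least $1/|a|$. So the average of $|\se\cdot b|^{-1/2}$ over our set is bounded uniformly in $b$ and $\delta$. Since $|\sum x_b|^{1/4}\leq\sum|x_b|^{1/4}$, the sum of these other terms is bounded on half of the set by a constant independent of $\delta$. Let $\delta\to0$.
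\end{proof}

\begin{proposition}\label{break}
Any relation $\ft$ ceases to be a relation after at most two remote extensions. In each of them $v$ may be taken arbitrarily far along a suitable remote sequence, and then $\e$ arbitrarily small.
\end{proposition}
\begin{proof}
{\it Choice of a site $p$.} Let $F=F_\ft+c\cdot\nu$, with $JF=0$. It is the sum of a finite combination $\sum_{k\in\Z^d}x_k\mu_k$, in which $x_j=m$, and of at most two terms $\pm\mu_\fh$ with $\fh\in X_+$. Let $V=(T^1)^{-1}({\rm sign}\,x)$. Then $V\in c_0$ and $\|V\|\leq2$. By Constraint \ref{co1},
\[
\partial_VF[V]\geq\|x\|_{\ell^1}-\tfrac15(\|x\|_{\ell^1}+2)>0.
\]
Since $V$ is a norm limit of finitely supported sequences, $\partial_{V_p}F\neq0$ for some $p\in\Z^d$.

\smallskip
{\it The first extension.} Take any sequence of remote extensions. If $\ft$ is not a relation for infinitely many of them, we are done. Otherwise let
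\[
F^+=F_\ft^++\sum_{i\leq n}c_i^+\mu^+_{v_i}+c'\mu^+_v,\qquad JF^+=0.
\]
By Lemma \ref{semi}, $c^+\to c$ and $c'\to0$. The derivative $\partial_WA_{vv}$ is bounded. So Proposition \ref{asym} v) gives
\[
\partial_I\partial_WF^+[\mathbf 1_{v-p}]\longrightarrow2\,\partial_{V_p}F\neq0 .
\]
We fix $v$ so large that the left hand side is not zero, and that neither $\fh$ nor $\fk$ is a line parallel to $v-p$. Put $g_b=\partial_I\partial_{W_b}F^+$. Proposition \ref{asym} ii), applied to the extended normal form, shows that $g_b$ satisfies the hypotheses of Lemma \ref{pole} with $a=v-p$.

\smallskip
{\it The second extension.} We now start from the extended normal form, in which $I=\xi_{n+1}$ is one of the parameters. Write $F^+=\sum_{\mathfrak l}x_{\mathfrak l}\mu^+_{\mathfrak l}$, where $\mathfrak l$ runs over the finite set $S\cup\{v,j,\fh,\fk\}$. Let $C$ be the constant of Proposition \ref{asym} iii) for this normal form. By Lemmas \ref{aereg} and \ref{pole} there is a regular direction $\se$ such that
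\begin{equation}\label{big}
\Big|\sum_b\varpi_bg_b\Big|>C\sum_{\mathfrak l}|x_{\mathfrak l}|.
\end{equation}
Consider remote extensions by sites $v'$ in this direction, with new action $I'$, and suppose that $\ft$ is a relation for infinitely many of them. By Lemma \ref{semi}, the coefficient of each $\mathfrak l$ tends to $x_{\mathfrak l}$, and the coefficient $c''$ of $v'$ is $O(|v'|^{-2})$. The vanishing of the mixed derivative $\partial_I\partial_{I'}$ reads
\[
\sum_{\mathfrak l}\big(x_{\mathfrak l}+o(1)\big)\partial_IA^+_{\mathfrak lv'}+c''\,\partial_IA^+_{v'v'}=O(|v'|^{-3}).
\]
We multiply by $|v'|^2$. The term containing $c''$ tends to zero, by Proposition \ref{asym} iv). By Proposition \ref{asym} iii) and \eqref{big}, the sum stays away from zero. This is a contradiction.
\end{proof}

\subsection{Breaking all the relations}
\begin{proposition}\label{free}
Given a good normal form and $j\in S^c$, the site $j$ becomes admissible after finitely many remote extensions. In each of them $\e$ may be taken arbitrarily small.
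\end{proposition}
\begin{proof}
By Proposition \ref{break} we may assume that $\ft_0$ is not a relation, and by Lemma \ref{semi} we can keep it so. Then $m$ is bounded on the set of relations, so this set is compact. Suppose that it is not empty, and let $q$ be the largest dimension of a relation. By \eqref{strata}, there are only finitely many relations of dimension $q$.

By Lemma \ref{semi}, in a remote extension with $v$ large all the relations lie in any prescribed neighborhood of the old ones. By \eqref{strata} again, none of them has dimension $>q$, and those of dimension $q$ were already relations. So Proposition \ref{break} allows us to decrease the number of relations of dimension $q$. When none is left, $q$ decreases. After finitely many extensions there are no relations at all.

We claim that $j$ is then admissible. By (T2), $F_\ft+\nu\cdot\ell\notin\Z$ for every type $\ft$ and every $\ell$. Recall that $X\setminus\{j\}$ is compact, and that a missing normal frequency can be represented by $\mu_\fg=0$. Together with (T1) and the Melnikov conditions, this gives (A1) for every $M$. It also gives (A3) for $m\neq0$. The absence of relations gives (A4) for $m\neq0$. For $m=0$, both conditions follow from Constraint \ref{co3} and (T2). Finally $J\nu_1,\dots,J\nu_n,J\mu_j$ are independent, so (A2) holds for large $M$.
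\end{proof}

\section{Proof of Theorems \ref{teo1} and \ref{teo2}}\label{end}
We start from the good normal form of Lemma \ref{basegood} and proceed in rounds. We fix an enumeration of $\Z^d$. In each round we take the first site $j$ which is not yet tangential, make it admissible by Proposition \ref{free}, add it by Proposition \ref{open}, and perform one more remote extension.

Numbering the single steps, we obtain good normal forms on sets $S_1\subset S_2\subset\cdots$, with $\#S_n=n$ and $\bigcup S_n=\Z^d$. Let $\Psi_n,E_n$ be the objects attached to them. On the $n$--th torus the mass is $\sum\xi_i$. So, undoing the change of phase of \S\ref{form}, the function
\[
u(t)=\Psi_n(\theta-\hat\omega^{(n)}t),\qquad\hat\omega^{(n)}_i=\omega_i+2\kappa\sum_{i'}\xi_{i'},
\]
solves \eqref{nls}. The same holds at every point of $\cK$. By \eqref{conj} this proves Theorem \ref{teo2}, with $S=S_n$ and $n$ large.

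Consider the last extension of the $r$--th round. Let $\ell\neq0$ be supported on the earlier sites, with $|\ell|\leq r$. If $\eta(\ell)=0$, then $J(\hat\omega\cdot\ell)\neq0$ by (b). If $\eta(\ell)\neq0$, the derivative of $\hat\omega\cdot\ell$ in the new action tends to $2\kappa\eta(\ell)$ along the remote sequence, by Proposition \ref{asym} iii). So for $v$ large, (T2) gives $\hat\omega\cdot\ell\notin\Z$ for all these $\ell$.

Once the $n$--th normal form is constructed, we choose $0<\varrho_n\leq\varrho_{n-1}/2$. By Proposition \ref{open}, we can make the next step change by less than $\varrho_n$ the marked point, the frequencies $\hat\omega_i$ with $i\leq n$, the operator $E$, and the map $\Psi$ in $C^1$. All later steps together change them by less than $2\varrho_n$. We take $\varrho_n$ so small that:
\begin{itemize}
\item the actions $\xi_1,\dots,\xi_n$ have positive limits;
\item the finitely many conditions $\hat\omega\cdot\ell\notin\Z$ obtained so far persist in the limit;
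\item $\|\Psi_n(\theta)-\Psi_n(\theta')\|_\alpha>4\varrho_n$ whenever some coordinates of $\theta,\theta'\in\T^n$ are at distance at least $1/n$.
\end{itemize}
The last requirement can be met because $\Psi_n$ is injective.

We regard the $\Psi_n$ as functions on $\T^{\Z^d}$. They converge uniformly, together with each first partial derivative, to a continuous injective map $\Psi$. The actions and the frequencies converge componentwise, and ii) holds. The solutions $\Psi_n(\theta-\hat\omega^{(n)}t)$ converge in $\mathcal A_\alpha$, locally uniformly in $t$, which gives i). Item iv) holds if the first marked point is close to $\xi^0$ and $\varrho_1$ is small.

The operators $E_n(\theta)$ converge in norm to an operator $E(\theta)$ with columns $(\ii\sqrt{\xi_k}e^{\ii\theta_k})^{-1}\partial_{\theta_k}\Psi(\theta)$. By Constraint \ref{co2}, $\|E-E^1\|\leq1/(2C_1)$, so $E$ is invertible on $\ell^1$. This is the first assertion of iii).

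Let $\mathcal T$ be the closed real span of the $\partial_{\theta_k}\Psi(\theta)$ in $L^2$. It is isotropic, because the tori $\Psi_n(\T^n)$ are. Let $u$ be symplectically orthogonal to $\mathcal T$, and let $u'$ be $u$ minus its real orthogonal projection on $\mathcal T$. Then $u'$ is orthogonal to $\mathcal T$ for both the real and the imaginary part of the Hermitian product. The complex span of $\mathcal T$ is dense in $L^2$, since $E$ is invertible. So $u'=0$ and $u\in\mathcal T$. Hence $\mathcal T$ is Lagrangian, and Theorem \ref{teo1} is proved.\qed

\appendix
\section{The KAM iteration}
{\em The scheme is the classical one. We include it in order to check that it preserves our class of Hamiltonians.}

\begin{proposition}\label{kam}
Let $N$ be as in \eqref{N}, with the $C^3$ and Lipschitz bounds on the frequencies at most $C_0$. Let $R,P$ be real and invariant. Assume that $R$ has no principal monomials, $\|R\|_{s,r}\leq C_0$ and $\|P\|_{s,r}\leq\epsilon$. There are $c_1=c_1(\tau)$ and $c_2=c_2(C_0,S,s,\tau)>0$ such that the following holds if $\epsilon\leq c_2(\gamma r)^{c_1}$.

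For all the parameters there are $N^+$ and $R^+$ of the same kind as $N$ and $R$, and a convergent product $\Phi_\infty$ of flows of real invariant Hamiltonians, with
\[
\|N^+-N\|_{s/2,r/2}+\|R^+-R\|_{s/2,r/2}\leq\epsilon^{1/2},\qquad|F\circ\Phi_\infty-F|_{s/2,r/2}\leq\epsilon^{1/2}|F|_{s,r}
\]
for every $F$. If $N^+$ satisfies the Melnikov conditions at $(\xi,0)$ with constant $\gamma$, then $(N+R+P)\circ\Phi_\infty={\rm const}+N^++R^+$ holds at $(\xi,0)$, together with its derivatives of order $\leq2$ in the parameters.
\end{proposition}
\begin{proof}
We describe one step. Let $\Pi$ be the projection on the principal monomials, and let $\cS_K$ be $\cS$ followed by the truncation to $|\ell|\leq K$. We solve
\[
F=\Pi P+\Pi\{R,\cS_KF\}.
\]
The last operator raises the degree, and principal monomials have degree $\leq3$. So $F$ is given by a Neumann series with four terms. Let $F_0$ be the trivial part of $F$ and $F_>$ its part with $|\ell|>K$. Put $\chi=\cS_KF$, $\mathcal L=\{\cdot,\chi\}$ and $G=F_0+F_>-F$. Define
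\begin{gather*}
N_1=N+F_0,\qquad R_1=R+(1-\Pi)(P+\mathcal LR),\\
P_1=F_>+\sum_{i\geq2}\frac{\mathcal L^{i-1}G+\mathcal L^iR}{i!}+\sum_{i\geq1}\frac{\mathcal L^iP}{i!}.
\end{gather*}
Wherever the Melnikov divisors with $|\ell|\leq K$ are at least $\gamma_\ell/2$, we have $\{N,\chi\}=G$. There the flow of $\chi$ transforms $N+R+P$ into $N_1+R_1+P_1$. By Lemmas \ref{alg} and \ref{homol}, after decreasing $s$ and $\log r$ by $20\delta$,
\[
\|F\|+\|\chi\|+\|R_1-R\|\leq\Gamma\epsilon,\qquad\|P_1\|\leq\Gamma(\epsilon^2+e^{-\delta K}\epsilon),\qquad\Gamma=C(\gamma r\delta)^{-c},
\]
with $c=c(\tau)$.

We iterate with $\delta_i=2^{-i}s/100$, $\epsilon_i=\epsilon^{(3/2)^i}$ and $K_i=\delta_i^{-1}\log(1/\epsilon_i)$. For $c_1$ large and $c_2$ small, we have $(r\delta_i)^{-2}\Gamma_i\leq\epsilon_i^{-1/4}$ and $(K_i+2)\epsilon_i^{2/3}\leq\frac14\gamma\jap{K_i}^{-\tau}$ for all $i$. By the first inequality the $i$--th perturbation is at most $\epsilon_i$, the bounds $2C_0$ are preserved, and the scheme converges with the stated estimates. The limit map is $C^1$--close to the identity, hence injective on a smaller domain.

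The frequencies at step $i$ differ from the final ones by at most $\epsilon_i^{2/3}$. Suppose that the final ones satisfy the Melnikov conditions at $(\xi,0)$. By the second inequality, the divisors used at step $i$ are at least $\frac34\gamma_\ell$ at this point. They are then at least $\frac12\gamma_\ell$ in a neighborhood, since the $\mu_k$ are equicontinuous. So each step is an exact conjugacy near $(\xi,0)$, and we pass to the limit in $C^3$.
\end{proof}

\section{The measure estimate}\label{appmeas}
\begin{lemma}\label{meas}
There is $c=c(d)>0$ such that the following holds with $\tau=(n+3)/c$. Consider a system of frequencies with bounds $C_0$, at $\lambda=0$, on a cube $B\subset\R^n$ of side at most $1$. Consider the functions
\[
F=\nu\cdot\ell+\sum_{i=1}^4m_i\mu_{\fh_i},\qquad|\ell|\geq L\geq1,\quad\fh_i\in X,
\]
where $(m_i)$ runs over a given subset of $\Z^4\cap[-M,M]^4$. Assume that they all satisfy $|JF|\geq|\ell|/C_0$ on $B$. Then the set where one of them satisfies $\dist(F,\Z)<\gamma|\ell|^{-\tau}$ has measure at most $C\gamma^c$, with $C=C(n,d,M,C_0)$.
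\end{lemma}
\begin{proof}
By continuity it suffices to take $\fh_i=h_i\in\Z^d$. For a single $F$, divide $B$ into a bounded number of cubes, on each of which a fixed directional derivative of order $1$ or $2$ has modulus at least $|\ell|/C$. Only $C|\ell|$ integers are close to the range of $F$. So the elementary sublevel estimate on segments gives
\begin{equation}\label{sub}
{\rm meas}\{\dist(F,\Z)<\delta\}\leq C|\ell|\delta^{1/2}.
\end{equation}

We now group the quadruples $(h_1,\dots,h_4)$. Let $Q=8d(d+1)+2$, $T_0\geq2$ and $T_{l+1}=T_l^Q$. Let $Y_l(h)$ be the real span of the $b\in\Z^d$ with $|b|\leq T_l$ and $|h\cdot b|\leq T_l$. These spaces increase with $l$. So for each quadruple there is $l\leq4d$ such that $Y_l(h_i)=Y_{l+1}(h_i)$ for all $i$. We record $l$, a basis of each $Y_l(h_i)$ made of such vectors $b$, and the corresponding values $h_i\cdot b$. For a given $l$ this produces at most $CT_l^{4d(d+1)}$ classes.

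Take two quadruples $(h_i),(h_i')$ in the same class. If $b\in Y_l(h_i)$, then $h_i\cdot b=h_i'\cdot b$. For any other $b$, either $|b|>T_{l+1}$, or both $|h_i\cdot b|$ and $|h'_i\cdot b|$ exceed $T_{l+1}$. Hence $\dist(h_i,h_i')\leq2/T_{l+1}$, and the two functions $F$ differ by at most $C/T_{l+1}$.

We apply \eqref{sub} to one representative of each class, with $\delta+C/T_{l+1}$ in place of $\delta$. For fixed $\ell$ the total measure is at most
\[
C|\ell|\sum_{l\leq4d}T_l^{4d(d+1)}\big(\delta^{1/2}+T_{l+1}^{-1/2}\big)\leq C|\ell|\big(T_0^{c'}\delta^{1/2}+T_0^{-1}\big),
\]
with $c'=c'(d)$. Optimizing in $T_0$ gives $C|\ell|\delta^c$, with $c=1/(2c'+2)$. It remains to take $\delta=\gamma|\ell|^{-\tau}$ and to sum over $\ell$.
\end{proof}

\end{document}
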